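\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,mathrsfs}
\title{An $L^1$ Hessian Estimate for Stationary Harmonic Maps into General Target Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{conv}{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\maketitle

\begin{abstract}
We prove that the second derivatives of a stationary harmonic map into any closed Riemannian manifold are locally bounded in $L^1$, and even in the Hardy space, in terms of the energy. This confirms a conjecture of Rivi\`ere for stationary maps in all dimensions.
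\end{abstract}

\section{Introduction}\label{intro}

A sequence of harmonic maps with bounded energy may concentrate along a set of codimension two, where harmonic spheres split off \cite{SU,Lin}. This limits the estimates that can hold in terms of the energy alone. As soon as the target contains a non-constant harmonic $2$-sphere, there is no such bound for the second derivatives in $L^p$ with $p>1$. The $L^1$-norm, however, is unchanged when a sphere concentrates. For maps into a round sphere it is indeed bounded, and this fact underlies the energy quantisation theorem of Lin and Rivi\`ere \cite{LR}. Rivi\`ere \cite{Riv} conjectured that the bound holds for every closed target. The purpose of this paper is to prove it for stationary harmonic maps, and so in particular for smooth ones.

Let $(\mathcal{M},g)$ be a smooth Riemannian manifold without boundary, of dimension $m\ge3$. Let $\mathcal{N}\subset\R^n$ be a smooth, compact submanifold without boundary. A map $u\in W^{1,2}_{\mathrm{loc}}(\mathcal{M};\mathcal{N})$ is \emph{stationary harmonic} if it is a critical point of the Dirichlet energy under compactly supported variations in the target and in the domain. A short form of our main result reads as follows.

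\begin{thm}\label{abridged}
For every compact set $\mathcal{K}\subset\mathcal{M}$ and every $\Lambda>0$ there is a constant $C=C(\mathcal{M},g,\mathcal{K},\mathcal{N},\Lambda)$ with the following property. If $u\colon\mathcal{M}\to\mathcal{N}$ is stationary harmonic and $\int_{\mathcal{M}}|Du|_g^2\,\mathrm{dvol}_g\le\Lambda$, then $u\in W^{2,1}_{\mathrm{loc}}(\mathcal{M};\R^n)$ and
\[
\int_{\mathcal{K}}|D^2u|_g\,\mathrm{dvol}_g\le C.
\]
\end{thm}

\noindent The full statement is Theorem \ref{full}. It bounds $D^2u$ in the local Hardy space, and it bounds $\int|D^lu|^{2/l}$, taken over the regular set, for every order $l$. Stationarity is used throughout, and we make no claim about maps that are only weakly harmonic.

Several special cases are known. For spheres, H\'elein \cite{Hel} wrote the nonlinearity of the harmonic map equation as a sum of div-curl products. By the theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS} it then lies in the Hardy space, and the Hessian bound follows from linear theory \cite{LR}. This argument extends to homogeneous targets, but depends on their symmetry. For general targets and two-dimensional domains, the conjecture was proved by Lamm and Sharp \cite{LS}. For energy minimisers, where concentration does not occur, better integrability is available \cite{CN,NV1}. For general stationary maps, the $\eps$-regularity theorem of Evans \cite{Eva} and Bethuel \cite{Bet} and a covering argument bound the pointwise Hessian only in weak $L^1$. Naber and Valtorta proved an $L^1$ Hessian estimate for Yang--Mills fields \cite{NV2}, and later the energy identity for stationary harmonic maps into general targets \cite{NV3}. Roughly speaking, the energy identity controls the sum of the \emph{squares} of the oscillations of $u$ over the scales of a neck, while Theorem \ref{abridged} requires the sum of the oscillations themselves. To our knowledge, the theorem is new for general targets in every dimension $m\ge3$, even for smooth maps.

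Our method resembles that of Moser and Roberts \cite{MR}. They study the Dirichlet energy weighted by a power of the distance to a free boundary, and prove that it decays by combining a Caccioppoli-type inequality with a blow-up argument. We use similar tools for the weighted energy
\begin{equation}\label{weighted}
\int_{B_r(x)}\dist(\cdot,L)^2\,|Du|^2,
\end{equation}
where $L$ is the plane of codimension two that makes the integral smallest. There are two main differences. First, in \cite{MR} a Hardy space estimate, available because the target is a sphere, is used to prove decay. Here the order is reversed: the Caccioppoli inequality comes from inner variations, and the Hardy space estimate is the conclusion. Second, the weights in \cite{MR} belong to the Muckenhoupt class $A_2$, whereas $\dist(\cdot,L)^2$ just fails to do so. In our blow-up, part of the weighted energy may concentrate on $L$, and then there is no decay.

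The central observation is that the concentrated part has a \emph{subharmonic} density $w$, once the displacement of the centre of mass has been subtracted. Moreover, $w$ controls the logarithmic singularity of the blow-up limit along $L$, which is the term responsible for long necks; see Lemmas \ref{subharmonic} and \ref{upper}. If $w$ is small, then the re-scaled form of \eqref{weighted} decays. If it is not, then the mean value inequality forces this quantity to be much larger, on average, at a smaller scale. Either alternative can be absorbed when we sum over all scales.

Some ideas are borrowed. After re-scaling, \eqref{weighted} is the square of a $\beta$-number in the sense of Jones \cite{Jon}, and Lemma \ref{nonflat} is a qualitative relative of the $L^2$ approximation theorem in \cite{NV1}. Lemmas \ref{cacc} and \ref{firstorder} follow Allard's treatment of the excess of a varifold \cite{All} and Lin's analysis of defect measures \cite{Lin}. Subtracting the centre of mass is familiar from Almgren's work \cite{Alm}, and inequalities between three scales from Simon's \cite{Sim}. The use of inner variations to control the radial energy in a neck goes back to \cite{SU} in two dimensions and is a central part of \cite{NV3}. We do not use the results of \cite{NV1,NV2,NV3}. The only substantial facts about harmonic maps that we quote are the monotonicity formula and $\eps$-regularity.

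The paper is organised as follows. Section \ref{coord} introduces the weighted energy, and Section \ref{firstvar} records the Euler--Lagrange equations. In Section \ref{mon} we use the monotonicity formula to show that the weighted energy is small at most scales. Section \ref{small} deals with balls of small energy. The blow-up is set up in Section \ref{blowup} and its concentrated part is analysed in Section \ref{conc}. We prove the decay estimate and sum it in Section \ref{decay}, and deduce the main theorem in Section \ref{hardy}.

\begin{conv}
The letters $C$ and $c$ denote positive constants that may change from line to line. Unless we say otherwise, they depend only on $m$, $g$, $\mathcal{N}$, $\Lambda$ and the exponents in the statement at hand. Repeated coordinate indices are summed.
\end{conv}

\section{Local Coordinates and the Weighted Energy}\label{coord}

Let $B_r(x)$ denote the open Euclidean ball in $\R^m$, and let $B_r=B_r(0)$. We cover $\mathcal{K}$ by finitely many small coordinate balls and multiply the metric by a constant in each. It then suffices to prove estimates in $B_1$ when $g$ is a smooth metric on $\overline{B_8}$ whose matrix has eigenvalues in $[\frac14,4]$. We fix such a metric and write $\mathscr{S}$ for the set of stationary harmonic maps $u\colon(B_8,g)\to\mathcal{N}$ with
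\[
\int_{B_8}|Du|^2\dd x\le\Lambda .
\]
Norms and distances without a subscript $g$ are Euclidean. For $e\in\R^m$ we write $e\cdot Du=e_i\partial_iu$. We set $r_j=2^{-j}$.

By a \emph{plane} we always mean an affine subspace $L\subset\R^m$ of dimension $m-2$, and we write $d_L=\dist(\cdot,L)$. Given $u$, define the measure $\mu=|Du|^2\dd x$ and the quantities
\[
\Theta(x,r)=r^{2-m}\mu(B_r(x)),\qquad
\beta(x,r)=\min_L\left(r^{-m}\int_{B_r(x)}d_L^2\dd\mu\right)^{1/2}.
\]
The minimum is attained, as only planes meeting $\overline{B_r(x)}$ need to be considered. We write $\beta_u$ when the map has to be specified. Clearly
\begin{equation}\label{compare}
\beta(x,r)^2\le\Theta(x,r),\qquad
\beta(x,r)\le\left(\frac{r'}{r}\right)^{m/2}\beta(x',r')\quad\text{if }B_r(x)\subset B_{r'}(x').
\end{equation}

For $0<\alpha<2$ we have $\int_{B_r(x)}d_L^{-\alpha}\le Cr^{m-\alpha}$. With $\alpha=\frac23$, H\"older's inequality gives
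\begin{equation}\label{holder1}
\left(r^{-m}\int_{B_r(x)}|F|^{1/2}\right)^4\le Cr^{-m-2}\int_{B_r(x)}d_L^2|F|^2
\end{equation}
for every measurable $F$. With $\alpha=1$ and $|Du|=d_L^{-1/2}(d_L|Du|)^{1/2}|Du|^{1/2}$, it gives
\begin{equation}\label{holder2}
r^{1-m}\int_{B_r(x)}|Du|\le C\beta(x,r)^{1/2}\,\Theta(x,r)^{1/4}.
\end{equation}

We also need the mean value inequality with small exponents.

\begin{lem}[\cite{GT}, Theorem 9.20]\label{meanvalue}
Let $p,K>0$ and $B_r(x)\subset B_8$. If $F\ge0$ is smooth and $\Delta_gF\ge-Kr^{-2}F$ in $B_r(x)$, then
\[
\sup_{B_{r/2}(x)}F^p\le C(m,g,p,K)\,r^{-m}\int_{B_r(x)}F^p .
\]
\end{lem}

\noindent The corresponding inequality holds for non-negative subharmonic functions on Euclidean balls of any dimension. Here smoothness is not required, as one sees by mollification.

\section{The First Variation}\label{firstvar}

Variations in the target show that every $u\in\mathscr{S}$ is a weak solution of
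\begin{equation}\label{EL}
\Delta_gu+\tr_gA(u)(Du,Du)=0,
\end{equation}
where $A$ is the second fundamental form of $\mathcal{N}$. Variations in the domain give
\begin{equation}\label{inner}
\int\Big(\partial_k\big(\xi_kg^{ij}\sqrt{\det g}\big)\langle\partial_iu,\partial_ju\rangle-2g^{ij}\sqrt{\det g}\,\langle\partial_iu,\partial_ku\rangle\,\partial_j\xi_k\Big)\dd x=0
\end{equation}
for all $\xi\in C_0^\infty(B_8;\R^m)$. For the Euclidean metric, the integrand is
\[
T(u,\xi):=|Du|^2\dv\xi-2\langle\partial_iu,\partial_ju\rangle\,\partial_i\xi_j .
\]

At small scales we may replace the metric by the Euclidean one, up to an error. Let $p\in B_4$ and $0<\lambda\le\frac1{12}$. A \emph{re-scaling with centre $p$ and factor $\lambda$} is a map
\[
\Phi(x)=p+\lambda Gx,\qquad\text{where } G^Tg(p)G=I.
\]
Both $G$ and $G^{-1}$ have operator norm at most $2$. We are free to multiply $G$ from the right by an orthogonal matrix, so $\Phi$ can be chosen to map $\R^{m-2}\times\{0\}$ onto any given plane through $p$. The map $v=u\circ\Phi$ is stationary harmonic in $B_{12}$ for the metric $\tilde g=G^T(g\circ\Phi)G$, which satisfies $|\tilde g-I|+|D\tilde g|\le C\lambda$. Hence \eqref{inner} implies
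\begin{equation}\label{almost}
\left|\int T(v,\xi)\dd x\right|\le C\lambda\|\xi\|_{C^1}\int_{B_{12}}|Dv|^2\dd x\le C\lambda\|\xi\|_{C^1}\Theta(p,24\lambda)
\end{equation}
for all $\xi\in C_0^\infty(B_{12};\R^m)$.

\section{Monotonicity Formula}\label{mon}

The monotonicity formula \cite{Pri,GB} states the following. There are constants $C$ and $R_0>0$ such that for $u\in\mathscr{S}$, $x\in B_4$ and $0<t<r\le R_0$,
\begin{multline}\label{monformula}
e^{Ct}t^{2-m}\int_{\{d<t\}}|Du|_g^2\,\mathrm{dvol}_g+\int_{\{t<d<r\}}d^{2-m}|\mathrm{grad}_gd\cdot Du|^2\,\mathrm{dvol}_g\\
\le e^{Cr}r^{2-m}\int_{\{d<r\}}|Du|_g^2\,\mathrm{dvol}_g,
\end{multline}
where $d$ is the geodesic distance from $x$. To express this in our coordinates, set
\[
\mathscr{R}(x,r)=r^{-m}\int_{B_r(x)}|(x'-x)\cdot Du(x')|^2\dd x'.
\]

\begin{lem}\label{monlem}
There is a constant $\Lambda_1$ such that for all $u\in\mathscr{S}$, $x\in B_4$ and $r\le2$,
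\[
\Theta(x,r)\le\Lambda_1\qquad\text{and}\qquad\sum_{j=0}^\infty\mathscr{R}(x,r_j)\le\Lambda_1 .
\]
\end{lem}

\begin{proof}
Radii bounded away from $0$ are controlled by $\Lambda$. For small radii, the first bound follows from \eqref{monformula}, since $d(x')$ is comparable to $|x'-x|$. The vectors $x'-x$ and $(d\,\mathrm{grad}_gd)(x')$ differ by at most $C|x'-x|^2$. Thus for small $r$,
\[
\mathscr{R}(x,r)\le Cr^{-m}\int_{B_r(x)}d^2|\mathrm{grad}_gd\cdot Du|^2\,\mathrm{dvol}_g+Cr^2\Theta(x,r).
\]
We sum over dyadic radii and use \eqref{monformula} with $t\to0$.
\end{proof}

It follows that, at most scales, the energy lies close to a plane.

\begin{lem}\label{nonflat}
For every $\delta>0$ there is a constant $C_\delta$ such that all $u\in\mathscr{S}$ satisfy
\[
\sum_{j=0}^\infty\mu\big(\{x\in B_3:\beta(x,r_j)>\delta\}\big)\le C_\delta .
\]
\end{lem}

\begin{proof}
We claim that there is $\kappa\in(0,\frac1{16})$ such that for $u\in\mathscr{S}$, $x\in B_3$ and $r\le\kappa$,
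\begin{equation}\label{drop}
\beta(x,r)>\delta\quad\Longrightarrow\quad r^{2-m}\int_{B_{8r}(x)}\mathscr{R}(x',16r)\dd\mu(x')\ge\kappa .
\end{equation}
Otherwise there are $u_k\in\mathscr{S}$, $x_k\in B_3$ and $R_k\to0$ for which the left-hand inequality holds, while the re-scaled integral on the right tends to $0$. Let $v_k=u_k\circ\Phi_k$, where $\Phi_k$ is a re-scaling with centre $x_k$ and factor $R_k$. The maps $v_k$ have bounded energy in $B_3$. They satisfy $\int_{B_2}d_L^2|Dv_k|^2\ge c\delta^2$ for every plane $L$, and
\begin{equation}\label{double}
\int_{B_3}\int_{B_3}|(x-x')\cdot Dv_k(x)|^2\,|Dv_k(x')|^2\dd x\dd x'\to0 .
\end{equation}
Along a subsequence, $\langle\partial_iv_k,\partial_jv_k\rangle\dd x\wto\sigma_{ij}\nu$ in $B_3$, where $\nu$ is a finite measure and $\sigma(x)$ is a positive semi-definite matrix with trace $1$. The support of $\nu$ is not contained in any plane. Hence its affine hull $P$ has dimension at least $m-1$.

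By \eqref{double}, for $\nu$-almost every $x$ we have $\sigma(x)(x-x')=0$ for all $x'$ in the support of $\nu$. So $\sigma(x)$ annihilates every vector parallel to $P$. As $\tr\sigma=1$, it follows that $P$ is a hyperplane and $\sigma=e\otimes e$, where $e$ is a unit normal of $P$. By \eqref{almost}, the measure $(I-2e\otimes e)\nu$ is divergence free. The matrix $I-2e\otimes e$ is constant and invertible, so $D\nu=0$ in $B_3$. This is impossible for a non-zero measure supported in a hyperplane, and \eqref{drop} follows.

For $r_j\le\kappa$, we use \eqref{drop}, Fubini's theorem and the bound for $\Theta$ to obtain
\[
\mu\big(\{x\in B_3:\beta(x,r_j)>\delta\}\big)\le\frac{C}{\kappa}\int_{B_4}\mathscr{R}(x',r_{j-4})\dd\mu(x').
\]
By Lemma \ref{monlem}, the sum of these terms is bounded. Each of the finitely many remaining terms is at most $\Lambda$.
\end{proof}

\section{Balls of Small Energy}\label{small}

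We use the $\eps$-regularity theorem of Bethuel \cite{Bet}, together with the standard interior estimates for smooth harmonic maps (see \cite{Sch,LW}), in the following form. There is $\eps_0>0$ such that if $u\in\mathscr{S}$, $x\in B_4$, $r\le1$ and $\Theta(x,r)\le\eps_0$, then $u$ is smooth in $B_{r/2}(x)$ and
\begin{equation}\label{epsreg}
r^l\sup_{B_{r/2}(x)}|D^lu|\le C_l,\qquad l\ge1 .
\end{equation}
In such a ball, the weighted energy controls all derivatives linearly.

\begin{lem}\label{linear}
If $u\in\mathscr{S}$, $x\in B_4$, $r\le1$ and $\Theta(x,r)\le\eps_0$, then
\[
r^l\sup_{B_{r/8}(x)}|D^lu|\le C_l\,\beta(x,r),\qquad l\ge1 .
\]
\end{lem}

\begin{proof}
Let $F=|Du|_g^2$. The Bochner formula and \eqref{epsreg} give $\Delta_gF\ge-C(F+F^2)\ge-Cr^{-2}F$ in $B_{r/2}(x)$. Lemma \ref{meanvalue} with $p=\frac14$ and \eqref{holder1} yield $r\sup_{B_{r/4}(x)}|Du|\le C\beta(x,r)$. Now regard \eqref{EL} as a linear system for $u-u(x)$, with first order coefficients given by $A(u)(Du,\cdot)$. By \eqref{epsreg}, these coefficients satisfy scale invariant bounds of every order. The Schauder estimates complete the proof.
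\end{proof}

For $x\in B_4$ we define the \emph{regularity scale}
\[
r_u(x)=\max\{r_j:j\ge0,\ \Theta(x,r_j)\le\eps_0\},
\]
with $r_u(x)=0$ if there is no such $j$. It is positive at every Lebesgue point of $|Du|^2$. By \eqref{compare} and \eqref{epsreg}, we have $\beta(x,r)\le Cr/r_u(x)$ for $0<r\le r_u(x)$. Hence for every $q>0$,
\begin{equation}\label{below}
\sum_{j:\,r_j\le r_u(x)}\beta(x,r_j)^q\le C .
\end{equation}

\section{Caccioppoli-Type Inequality and Blow-Up}\label{blowup}

We now write $x=(y,z)\in\R^{m-2}\times\R^2$ and $\rho=|z|$, and we identify $L_0=\{z=0\}$ with $\R^{m-2}$. Its Lebesgue measure is denoted by $\mathrm{d}y$. Let $B'_t=\{|y|<t\}\subset L_0$ and $Z_t=B_t'\times\{\rho<t\}$. In this section and the next, the indices $i,j$ refer to $y$ and the indices $a,b$ refer to $z$.

We consider maps $v_k=u_k\circ\Phi_k$, where $u_k\in\mathscr{S}$ and $\Phi_k$ is a re-scaling with centre in $B_{7/2}$ and factor $\lambda_k$. Set $\nu_k=|Dv_k|^2\dd x$. We call $(v_k)$ a \emph{blow-up sequence} if there are positive numbers $\eps_k\to0$ and $c_0$ such that
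\begin{equation}\label{sequence}
\int_{Z_8}\rho^2\dd\nu_k\le\eps_k^2,\qquad\nu_k(Z_1)\ge c_0,\qquad\frac{\lambda_k}{\eps_k^2}\to0 .
\end{equation}
We fix such a sequence and pass to subsequences without changing the notation. The constants $C$ and $c$ will not depend on $c_0$. Note that $Z_8\subset B_{12}$. By Lemma \ref{monlem} and \eqref{almost}, we have $\nu_k(Z_8)\le C$ and
\begin{equation}\label{stat}
\int T(v_k,\xi)\dd x=o(\eps_k^2)\qquad\text{for every }\xi\in C_0^\infty(Z_8;\R^m).
\end{equation}

On a compact subset of $Z_8\setminus L_0$, the energy of $v_k$ is $O(\eps_k^2)$. By Lemma \ref{linear} and \eqref{compare}, all derivatives of $v_k/\eps_k$ are therefore locally bounded in this connected open set. After subtraction of constants, $v_k/\eps_k$ converges smoothly on compact subsets to a function
\[
f\colon Z_8\setminus L_0\to\R^n .
\]
The nonlinearity in \eqref{EL} is quadratic in the gradient, so $\Delta f=0$.

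Near $L_0$, the weighted energy controls the tangential derivatives.

\begin{lem}\label{cacc}
For large $k$,
\[
\int_{Z_7}|D_yv_k|^2\dd x\le C\eps_k^2 .
\]
In particular, $D_yf\in L^2(Z_7)$.
\end{lem}

\begin{proof}
Choose $\phi(y,z)=\phi_1(y)\phi_2(z)$ in $C_0^\infty(Z_8)$ with $\phi=1$ in $Z_7$. Then $|D_z\phi|\le C\rho$. For $\xi=(0,\phi^2z)$ we compute
\[
T(v_k,\xi)=2\phi^2|D_yv_k|^2+2\phi\,(z\cdot D_z\phi)|Dv_k|^2-4\phi\,\langle D\phi\cdot Dv_k,\,z\cdot D_zv_k\rangle .
\]
By Young's inequality, this is at least $\phi^2|D_yv_k|^2-C\rho^2|Dv_k|^2$. The claim follows from \eqref{sequence} and \eqref{stat}.
\end{proof}

Next we identify the limits of order $1$ and of order $\eps_k$. Weak convergence of measures refers to continuous test functions with compact support in $Z_7$. We fix $\zeta=\zeta(z)$ in $C_0^\infty(\{\rho<7\})$ with $\zeta=1$ for $\rho\le1$.

\begin{lem}\label{firstorder}
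There are a number $\vartheta\ge c_0/|B_1'|$ and a harmonic function $h\colon B_7'\to\R^2$ such that, along a subsequence,
\begin{align}
\nu_k&\wto\vartheta\dd y,&\langle\partial_av_k,\partial_bv_k\rangle\dd x&\wto\frac{\vartheta}{2}\delta_{ab}\dd y,\label{order0}\\
\eps_k^{-1}z_a\nu_k&\wto\vartheta h_a\dd y,&\eps_k^{-1}\langle\partial_iv_k,\partial_av_k\rangle\dd x&\wto-\frac{\vartheta}{2}\partial_ih_a\dd y.\label{order1}
\end{align}
\end{lem}

\begin{proof}
The four sequences of measures are bounded, by \eqref{sequence}, Lemma \ref{cacc} and the Cauchy--Schwarz inequality. They tend to $0$ locally in $Z_7\setminus L_0$. So we may assume that they converge to measures $\nu$, $S_{ab}$, $H_a$ and $P_{ia}$ on $B_7'$, respectively.

Let $\phi\in C_0^\infty(B_7')$ and $\psi\in C_0^\infty(B_7';\R^{m-2})$. We insert four vector fields in \eqref{stat}. In each case, the terms containing $D\zeta$ or two factors $D_yv_k$ contribute $O(\eps_k^2)$.

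The field $\xi=(\zeta\psi,0)$ gives $\int\dv\psi\dd\nu=0$. Thus $\nu=\vartheta\dd y$ for a constant $\vartheta$, and \eqref{sequence} gives the lower bound. The field $\xi=(0,\zeta\phi\,Qz)$, for a $2\times2$ matrix $Q$, gives
\[
\tr Q\int\phi\dd\nu=2Q_{ab}\int\phi\dd S_{ab}.
\]
This proves \eqref{order0}.

Now use $\xi=(\zeta z_a\psi,0)$ and $\xi=(0,\zeta\phi\,e_a)$, where $e_a$ is a standard basis vector of $\R^2$, and divide by $\eps_k$. In the limit,
\[
\int\dv\psi\dd H_a=2\int\psi_i\dd P_{ia}\qquad\text{and}\qquad\int\partial_i\phi\dd P_{ia}=0 .
\]
Hence $\partial_iH_a=-2P_{ia}$ and $\Delta H_a=0$. Weyl's lemma yields \eqref{order1}.
\end{proof}

At order $\eps_k^2$, we may assume that
\[
\eps_k^{-2}\rho^2\nu_k\wto\rho^2|Df|^2\dd x+X,\qquad
\eps_k^{-2}|D_yv_k|^2\dd x\wto|D_yf|^2\dd x+Y,
\]
for non-negative measures $X$ and $Y$ on $B_7'$. Define
\[
W=X-\vartheta|h|^2\dd y .
\]
If $e\colon B_7'\to\R^2$ is continuous, then expanding the square and using Lemma \ref{firstorder}, we find
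\begin{equation}\label{order2}
\eps_k^{-2}|z-\eps_ke(y)|^2\,\nu_k\wto\rho^2|Df|^2\dd x+W+\vartheta|h-e|^2\dd y .
\end{equation}
The choice $e=h$ shows that $W\ge0$. The choice $e=0$ shows that
\begin{equation}\label{mass}
\int_{Z_7}\rho^2|Df|^2\dd x+W(B_7')+\vartheta\int_{B_7'}|h|^2\dd y\le1 .
\end{equation}
In the same way,
\[
\eps_k^{-2}\sum_i|\partial_iv_k+\eps_k\partial_ih_a\,\partial_av_k|^2\dd x\wto|D_yf|^2\dd x+Y-\vartheta|Dh|^2\dd y+\frac{\vartheta}{2}|Dh|^2\dd y,
\]
and therefore
\begin{equation}\label{tilt}
2Y\ge\vartheta|Dh|^2\dd y .
\end{equation}

\section{Concentration of the Weighted Energy}\label{conc}

We keep the blow-up sequence of the previous section. Let $\partial_\rho$ and $\partial_\tau$ be the derivatives along the radial and angular unit vectors in the variable $z$. Fix a smooth, non-increasing function $\gamma$ with $\gamma=1$ on $[0,1]$ and $\gamma=0$ on $[2,\infty)$, and set $\gamma_t(\rho)=\gamma(\rho/t)$.

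We first show that only the rotationally symmetric part of $f$ can be singular.

\begin{lem}\label{angular}
The function $\partial_\tau f$ is bounded in $Z_t\setminus L_0$ for every $t<7$.
\end{lem}

\begin{proof}
For a function $\psi$, let $\psi^\perp$ be the difference between $\psi$ and its average over the rotations about $L_0$. Then $f^\perp$ is harmonic in $Z_7\setminus L_0$. Wirtinger's inequality and \eqref{mass} give $\int_{Z_7}|f^\perp|^2\le\int_{Z_7}\rho^2|\partial_\tau f|^2\le1$.

Let $\psi\in C_0^\infty(Z_7)$. Then $\psi^\perp\in C_0^\infty(Z_7)$ vanishes on $L_0$, so $\psi^\perp=O(\rho)$ and $\Delta(\gamma_t\psi^\perp)=O(1/t)$. As $(1-\gamma_t)\psi^\perp$ is supported away from $L_0$,
\[
\int f^\perp\Delta\psi\dd x=\int f^\perp\Delta\psi^\perp\dd x=\int f^\perp\Delta(\gamma_t\psi^\perp)\dd x .
\]
The set $Z_7\cap\{\rho<2t\}$ has measure $Ct^2$. Hence the last integral is bounded by a fixed multiple of the $L^2$-norm of $f^\perp$ over this set, which tends to $0$ with $t$. So $f^\perp$ is harmonic in all of $Z_7$. It remains to note that $\partial_\tau f=\partial_\tau f^\perp$.
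\end{proof}

The next lemma is the main step of the proof.

\begin{lem}\label{subharmonic}
For every non-negative $\phi\in C_0^\infty(B_7')$,
\begin{equation}\label{virial}
\limsup_{t\to0}\int\phi(y)\,\rho|\gamma_t'(\rho)|\,|\partial_\rho f|^2\dd x\le\frac12\int\Delta\phi\dd W .
\end{equation}
In particular, $W=w\dd y$ for a non-negative subharmonic function $w$ on $B_7'$.
\end{lem}

\begin{proof}
For $t<\frac12$ let $\chi_t(\rho)=\int_0^\rho\sigma\gamma_t(\sigma)\dd\sigma$. Then $\chi_t=\rho^2/2$ for $\rho\le t$, it is constant for $\rho\ge2t$, and $0\le\chi_t\le\min\{\rho^2/2,2t^2\}$. We use the vector field
\[
\xi_t=\big(-\zeta\chi_t\,D\phi,\ \phi\,\gamma_t\,z\big).
\]
In $\{\rho\ge1\}$, its $C^1$-norm is $O(t^2)$. In $\{\rho<1\}$ we have $\partial_a(\xi_t)_i+\partial_i(\xi_t)_a=0$, so the mixed terms cancel and
\begin{equation}\label{expansion}
\begin{split}
T(v_k,\xi_t)={}&-\chi_t\Delta\phi\,|Dv_k|^2+2\chi_t\,\partial_i\partial_j\phi\,\langle\partial_iv_k,\partial_jv_k\rangle\\
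&+\phi\,(2\gamma_t+\rho\gamma_t')|D_yv_k|^2+\phi\,\rho|\gamma_t'|\big(|\partial_\rho v_k|^2-|\partial_\tau v_k|^2\big).
\end{split}
\end{equation}
We divide by $\eps_k^2$, integrate, and let $k\to\infty$ with $t$ fixed. The first term contributes $-\frac12\int\Delta\phi\dd X$ on $L_0$, and the third contributes $2\int\phi\dd Y$. The second contributes nothing on $L_0$, by Lemma \ref{cacc} and because $\chi_t\le\rho^2/2$. The fourth is supported away from $L_0$. Thus \eqref{stat} gives
\begin{equation}\label{limitid}
\frac12\int\Delta\phi\dd X-2\int\phi\dd Y=\int_{Z_7\setminus L_0}T(f,\xi_t)\dd x .
\end{equation}
Since $h$ is harmonic, $\frac12\Delta|h|^2=|Dh|^2$. By \eqref{tilt}, the left-hand side of \eqref{limitid} is therefore at most $\frac12\int\Delta\phi\dd W$.

On the right-hand side we use \eqref{expansion} for $f$ and let $t\to0$. The region $\{\rho\ge1\}$ contributes $O(t^2)$. The integrals of the first three terms tend to $0$ by dominated convergence, as $\rho Df$ and $D_yf$ belong to $L^2(Z_7)$. The term with $\partial_\tau f$ tends to $0$ by Lemma \ref{angular}. This proves \eqref{virial}.

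In particular, $\Delta W\ge0$ in the sense of distributions. Such a distribution is given by a subharmonic function \cite[Theorem 4.1.8]{Hor}. (If $m=3$, this means a convex function.)
\end{proof}

Define
\[
\omega=\sup_{B_5'}w^{1/2}.
\]
By \eqref{mass} and the mean value inequality, $\omega\le C$. We now show that $\omega$ is the only obstruction to decay.

\begin{lem}\label{upper}
For every $t\in(0,1]$,
\[
\limsup_{k\to\infty}\ \eps_k^{-2}\inf_L\int_{Z_t}d_L^2\dd\nu_k\le C\big(t^{m+2}+\omega^2\big).
\]
\end{lem}

\begin{proof}
We apply \eqref{virial} with $\phi\in C_0^\infty(B_5')$ equal to $1$ in $B_4'$, and obtain
\begin{equation}\label{radial}
\limsup_{\sigma\to0}\int_{Z_4}\rho|\gamma_\sigma'|\,|\partial_\rho f|^2\dd x\le C\omega^2 .
\end{equation}
As $|\gamma'|$ has a positive lower bound on some interval, the $L^2$-norm of $\partial_\rho f$ over $Z_4\cap\{\sigma<\rho<2\sigma\}$ stays bounded as $\sigma\to0$. Its $L^1$-norm there is then $O(\sigma)$. Together with Lemmas \ref{cacc} and \ref{angular}, this gives $Df\in L^1(Z_4)$. Since $L_0$ has codimension two, $f\in W^{1,1}(Z_4)$.

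For $\psi\in C_0^\infty(Z_4)$, we test the equation $\Delta f=0$ with $(1-\gamma_\sigma)\psi$ and find
\[
\int D\psi\cdot Df\dd x=\lim_{\sigma\to0}\int\psi\,\gamma_\sigma'\,\partial_\rho f\dd x .
\]
Moreover, $\int\psi^2\rho^{-1}|\gamma_\sigma'|\dd x\to2\pi\int\psi(y,0)^2\dd y$. By the Cauchy--Schwarz inequality and \eqref{radial}, the above limit has modulus at most $C\omega\|\psi(\cdot,0)\|_{L^2}$. Hence
\[
\Delta f=\kappa\dd y\quad\text{in }Z_4,\qquad\text{where }\|\kappa\|_{L^2(B_4')}\le C\omega .
\]

Let $f_1$ be the Newtonian potential of $\kappa\dd y$, with $\kappa$ extended by $0$. Then
\[
|Df_1(y,z)|\le C\int_{B_4'}\frac{|\kappa(y')|}{(|y-y'|+\rho)^{m-1}}\dd y' .
\]
Young's convolution inequality gives $\|Df_1(\cdot,z)\|_{L^2(\R^{m-2})}\le C\omega/\rho$, and so $\int_{Z_4}\rho^2|Df_1|^2\le C\omega^2$. The function $f_2=f-f_1$ is harmonic in $Z_4$, and $\int_{Z_4}\rho^2|Df_2|^2\le C$ by \eqref{mass}. Lemma \ref{meanvalue} and \eqref{holder1} imply that $|Df_2|\le C$ in $Z_1$. Altogether,
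\begin{equation}\label{neck}
\int_{Z_t}\rho^2|Df|^2\dd x\le C\big(t^{m+2}+\omega^2\big).
\end{equation}

Finally, let $e$ be the first order Taylor polynomial of $h$ at $0$. By \eqref{mass} and the interior estimates for harmonic functions, $\vartheta|h-e|^2\le Ct^4$ in $B_t'$. The distance from $(y,z)$ to the plane $\{z=\eps_ke(y)\}$ is at most $|z-\eps_ke(y)|$. By \eqref{order2}, the upper limit in the statement is therefore at most
\[
\int_{Z_t}\rho^2|Df|^2\dd x+\int_{B_t'}\big(w+\vartheta|h-e|^2\big)\dd y\le C\big(t^{m+2}+\omega^2\big).\qedhere
\]
\end{proof}

On the other hand, no choice of plane can remove $W$. This gives a lower bound at smaller scales.

\begin{lem}\label{lower}
For every $q>0$ and $s\in(0,\frac12]$,
\[
c_0\,\omega^q\le Cs^q\liminf_{k\to\infty}\ \eps_k^{-q}\int_{Z_7}\beta_{v_k}(x,2s)^q\dd\nu_k(x),
\]
where $C$ does not depend on $s$.
\end{lem}

\begin{proof}
Fix $y_0\in B_6'$, regarded as a point of $\R^m$. We claim that
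\begin{equation}\label{pointlower}
\liminf_{k\to\infty}\eps_k^{-2}\beta_{v_k}(y_0,s)^2\ge cs^{-2}w(y_0).
\end{equation}
To prove this, we may assume that the lower limit is finite and work along a subsequence that attains it. Let $L_k$ be an optimal plane for $\beta_{v_k}(y_0,s)$. We can write
\[
d_{L_k}(y,z)=|Q_kz-e_k(y)|,
\]
where $Q_k$ is a $2\times2$ matrix, $e_k\colon\R^{m-2}\to\R^2$ is affine, and $Q_kQ_k^T+De_k(De_k)^T=I$. Then
\[
\int_{B_s(y_0)}|e_k(y)|^2\dd\nu_k\le2\int_{B_s(y_0)}\big(d_{L_k}^2+\rho^2\big)\dd\nu_k=O(\eps_k^2).
\]
Since $\nu_k\wto\vartheta\dd y$ with $\vartheta>0$, the quadratic forms $e\mapsto\int_{B_s(y_0)}|e(y)|^2\dd\nu_k$ on the finite-dimensional space of affine maps are uniformly positive definite for large $k$. So we may assume that $e_k/\eps_k$ converges to an affine map $e$, and that $Q_k$ converges to a matrix $Q$, which is then orthogonal. The functions $\eps_k^{-1}d_{L_k}$ and $\eps_k^{-1}|z-\eps_kQ^Te(y)|$ differ by $o(1)$ in the norm of $L^2(B_s(y_0),\nu_k)$. Hence \eqref{order2} and the subharmonicity of $w$ give
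\[
\liminf_{k\to\infty}\eps_k^{-2}\int_{B_s(y_0)}d_{L_k}^2\dd\nu_k\ge\int_{\{|y-y_0|<s\}}w\dd y\ge cs^{m-2}w(y_0).
\]
This proves \eqref{pointlower}.

If $x\in B_s(y_0)$, then $\beta_{v_k}(y_0,s)\le2^{m/2}\beta_{v_k}(x,2s)$. Thus by Fubini's theorem,
\[
\int_{B_6'}s^{2-m}\nu_k(B_s(y_0))\,\beta_{v_k}(y_0,s)^q\dd y_0\le C\int_{Z_7}\beta_{v_k}(x,2s)^q\dd\nu_k(x).
\]
We divide by $\eps_k^q$. By Fatou's lemma, \eqref{order0} and \eqref{pointlower}, the lower limit of the left-hand side is at least $c\vartheta s^{-q}\int_{B_6'}w^{q/2}\dd y$. The mean value inequality with exponent $q/2$ gives $\omega^q\le C\int_{B_6'}w^{q/2}\dd y$. As $\vartheta\ge c_0/|B_1'|$, the lemma follows.
\end{proof}

\section{Decay and Summability of the Weighted Energy}\label{decay}

Lemmas \ref{upper} and \ref{lower} combine to an inequality between three scales.

\begin{lem}\label{threescale}
Let $q,\eta>0$. There exist $\delta\in(0,1)$ and integers $j_2>j_1\ge1$ such that the following holds with $\theta=2^{-j_1}$ and $s=2^{-j_2}$. Suppose that $u\in\mathscr{S}$, $x\in B_3$ and $r\le\delta$. If
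\[
\Theta(x,\theta r)>\eps_0\qquad\text{and}\qquad\beta(x,r)\le\delta,
\]
then
\begin{equation}\label{three}
\beta(x,\theta r)^q\le\eta\,\beta(x,r)^q+\eta\,r^{2-m}\int_{B_r(x)}\beta(x',sr)^q\dd\mu(x')+r^{q/4}.
\end{equation}
\end{lem}

\begin{proof}
Fix dyadic numbers $s<\theta\le\frac1{192}$, to be specified below, and suppose that no $\delta$ has the required property. Then there are $u_k\in\mathscr{S}$, $x_k\in B_3$ and $R_k\to0$ such that $u_k$ satisfies $\Theta(x_k,\theta R_k)>\eps_0$ and $\beta_k:=\beta_{u_k}(x_k,R_k)\to0$, but \eqref{three} fails. By \eqref{compare},
\[
R_k^{1/4}<\beta_{u_k}(x_k,\theta R_k)\le\theta^{-m/2}\beta_k .
\]
Hence $\beta_k>0$ and $R_k/\beta_k^2\to0$. Set
\[
U_k=\beta_k^{-q}\beta_{u_k}(x_k,\theta R_k)^q,\qquad
V_k=\beta_k^{-q}R_k^{2-m}\int_{B_{R_k}(x_k)}\beta_{u_k}(x',sR_k)^q|Du_k(x')|^2\dd x' .
\]
Then $\eta+\eta V_k<U_k\le\theta^{-mq/2}$. We may assume that $U_k\to U$ and $V_k\to V$, with
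\begin{equation}\label{contra}
\eta+\eta V\le U<\infty .
\end{equation}

Let $L_k$ be an optimal plane for $\beta_k$ and let $p_k\in L_k$ be the point nearest to $x_k$. If $|p_k-x_k|>2\theta R_k$, then $d_{L_k}\ge\theta R_k$ in $B_{\theta R_k}(x_k)$, and so $\beta_k^2\ge\theta^m\eps_0$. Hence $|p_k-x_k|\le2\theta R_k$ for large $k$. Let $\Phi_k$ be a re-scaling with centre $p_k$ and factor $R_k/32$ that maps $L_0$ onto $L_k$. Then
\[
B_{\theta R_k}(x_k)\subset\Phi_k(Z_{192\theta})\qquad\text{and}\qquad\Phi_k(Z_8)\subset B_{R_k}(x_k).
\]
So $v_k=u_k\circ\Phi_k$ is a blow-up sequence with $\eps_k=C\beta_k$ and $c_0=c\,\eps_0\theta^{m-2}$, where $C$ and $c$ depend only on $m$.

Lemma \ref{upper} with $t=192\theta$ gives $U\le C\theta^q+C\theta^{-mq/2}\omega^q$. For $x\in Z_7$ we have $\beta_{v_k}(x,2s)\le C\beta_{u_k}(\Phi_k(x),sR_k)$. Thus Lemma \ref{lower} gives $\omega^q\le C\theta^{2-m}s^qV$. Consequently
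\[
U\le C_*\theta^q+C_*\theta^{2-m-mq/2}s^qV,
\]
with $C_*$ independent of $\theta$, $s$ and the sequence. We choose $\theta$ with $C_*\theta^q<\eta$, and then $s$ with $C_*\theta^{2-m-mq/2}s^q\le\eta$. This contradicts \eqref{contra}.
\end{proof}

We now sum over all scales. It is important that every positive exponent is allowed.

\begin{thm}\label{summable}
For every $q>0$ there is a constant $C$ such that all $u\in\mathscr{S}$ satisfy
\[
\sum_{j=0}^\infty\int_{B_2}\beta(x,r_j)^q\dd\mu(x)\le C .
\]
\end{thm}

\begin{proof}
Let $\eta=1/(2+2\Lambda_1)$ and take $\delta,j_1,j_2$ from Lemma \ref{threescale}. Choose $\phi\in C_0^\infty(B_3)$ with $0\le\phi\le1$ and $\phi=1$ in $B_2$, and set
\[
I_j=\int\phi(x)\,\beta(x,r_j)^q\dd\mu(x).
\]
As $\beta^2\le\Lambda_1$, we have $I_j\le C$ for all $j\ge0$.

Fix $j_0$ with $r_{j_0-j_1}\le\delta$. Let $j\ge j_0$, and write $r=r_{j-j_1}$ and $j'=j-j_1+j_2$. For each $x\in B_3$, either $r_j\le r_u(x)$, or $\beta(x,r)>\delta$, or Lemma \ref{threescale} applies. Therefore
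\[
I_j\le\eta I_{j-j_1}+\eta\,r^{2-m}\int\phi(x)\int_{B_r(x)}\beta(x',r_{j'})^q\dd\mu(x')\dd\mu(x)+E_j,
\]
where
\[
E_j=Cr^{q/4}+C\mu\big(\{x\in B_3:\beta(x,r)>\delta\}\big)+\int_{B_3\cap\{r_u\ge r_j\}}\beta(x,r_j)^q\dd\mu(x).
\]
By Lemma \ref{nonflat} and \eqref{below}, we have $\sum_{j\ge j_0}E_j\le C$.

In the double integral, only points $x'\in B_4$ occur, and $\phi(x)\le\phi(x')+Cr$. We integrate in $x$ first and use $\mu(B_r(x'))\le\Lambda_1r^{m-2}$. This gives
\[
I_j\le\eta I_{j-j_1}+\eta\Lambda_1I_{j'}+Cr_{j-j_1}+E_j .
\]
Now sum over $j_0\le j\le J$. Each of the two shifted sums has at most $j_2$ terms with an index outside this range, and each such term is bounded. Hence
\[
\sum_{j=j_0}^JI_j\le\frac12\sum_{j=j_0}^JI_j+C,
\]
with $C$ independent of $J$ and $u$. We absorb the finite sum on the right and let $J\to\infty$.
\end{proof}

\section{Hardy Space Estimate and Integrability of the Hessian}\label{hardy}

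It remains to pass from the energy measure to the Lebesgue measure. For $q>0$ and $x\in B_1$ set
\[
G_q(x)=\sum_{j\ge0:\ r_j\ge r_u(x)}r_j^{-2}\beta(x,r_j)^q .
\]

\begin{lem}\label{lebesgue}
For every $q>0$ and $u\in\mathscr{S}$, we have $\int_{B_1}G_q\dd x\le C$.
\end{lem}

\begin{proof}
The terms with $j\le1$ are bounded. Let $j\ge2$. If $r_j\ge r_u(x)$, then $\mu(B_{2r_j}(x))>\eps_0(2r_j)^{m-2}$ by the definition of $r_u$. For $x'\in B_{2r_j}(x)$ we have $\beta(x,r_j)\le2^m\beta(x',4r_j)$. Averaging in $x'$, we obtain
\[
r_j^{-2}\beta(x,r_j)^q\le Cr_j^{-m}\int_{B_{2r_j}(x)}\beta(x',r_{j-2})^q\dd\mu(x').
\]
The integral of the right-hand side over $x\in B_1$ is at most $C\int_{B_2}\beta(x',r_{j-2})^q\dd\mu(x')$. Now apply Theorem \ref{summable}.
\end{proof}

Let $\mathcal{F}$ consist of the functions $\psi\in C_0^\infty(B_1)$ with $|D\psi|\le1$, and write $\psi_t(x)=t^{-m}\psi(x/t)$. For a distribution $F$ on $B_8$ and $x\in B_1$, define
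\[
MF(x)=\sup_{\psi\in\mathcal{F}}\ \sup_{0<t<1}|(\psi_t*F)(x)| .
\]
Integrability of this maximal function is the local form of the Hardy space condition; see \cite{Sem}. We can now state and prove the complete version of Theorem \ref{abridged}.

\begin{thm}\label{full}
Let $u\colon(B_8,g)\to\mathcal{N}$ be stationary harmonic with $\int_{B_8}|Du|^2\dd x\le\Lambda$.
\begin{enumerate}
\item The map $u$ belongs to $W^{2,1}(B_1;\R^n)$, and
\[
\int_{B_1}\Big(|D^2u|+M(D^2u)+M\big(\tr_gA(u)(Du,Du)\big)\Big)\dd x\le C(m,g,\mathcal{N},\Lambda).
\]
\item For every integer $l\ge1$ and every $q>0$,
\begin{equation}\label{allorders}
\int_{B_1\cap\{r_u>0\}}\big(r_u^l|D^lu|\big)^q\,\frac{\mathrm{d}x}{r_u^2}\le C(m,g,\mathcal{N},\Lambda,l,q).
\end{equation}
In particular, $\int_{B_1\cap\{r_u>0\}}|D^lu|^{2/l}\dd x\le C$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{linear}, the integrand in \eqref{allorders} is at most $CG_q$. So the second statement follows from Lemma \ref{lebesgue}, with $q=2/l$ for the special case.

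For the first statement, we regard $D^2u$ as a distribution. Let $x\in B_1$ with $r_u(x)>0$, and let $\psi\in\mathcal{F}$ and $0<t<1$. If $t\le r_u(x)/8$, then Lemma \ref{linear} and the boundedness of $\beta$ give
\[
|(\psi_t*D^2u)(x)|\le Cr_u(x)^{-2}\beta(x,r_u(x))\le CG_{1/2}(x).
\]
If $t>r_u(x)/8$, let $r_j$ be the smallest dyadic number with $r_j\ge\max\{t,r_u(x)\}$. Then $r_j\le8t$. We move one derivative onto $\psi_t$ and use \eqref{holder2} and Lemma \ref{monlem}:
\[
|(\psi_t*D^2u)(x)|\le Cr_j^{-m-1}\int_{B_{r_j}(x)}|Du|\le Cr_j^{-2}\beta(x,r_j)^{1/2}\le CG_{1/2}(x).
\]
Hence $M(D^2u)\le CG_{1/2}$ almost everywhere in $B_1$, and Lemma \ref{lebesgue} bounds its integral.

A standard mollifier is a multiple of an element of $\mathcal{F}$. The mollifications of $D^2u$ are therefore dominated in $B_1$ by the integrable function $CG_{1/2}$. They converge almost everywhere, because $u$ is smooth near every point with $r_u>0$. So they converge in $L^1(B_1)$. It follows that the distribution $D^2u$ is an integrable function in $B_1$, with $|D^2u|\le CG_{1/2}$.

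Finally, by \eqref{EL}, the term $\tr_gA(u)(Du,Du)$ is a linear combination of first and second derivatives of $u$ with smooth coefficients. For a smooth function $\phi$ we have $M(\phi F)\le C\|\phi\|_{C^1}MF$, since $\phi$ can be absorbed in the test function. Moreover, $M(Du)$ is bounded in $L^2(B_1)$ by the Hardy--Littlewood theorem. This gives the remaining estimate.
\end{proof}

Theorem \ref{abridged} follows by the reduction in Section \ref{coord}, as the covariant Hessian differs from the Hessian in coordinates by at most $C|Du|$.

The theorem also gives quantitative information about necks, that is, about the region where the scale invariant gradient $r_u|Du|$ is small. The first integral below is the energy of this region. The second measures the length of the necks, integrated along the concentration set.

\begin{cor}
Let $0<q<1$. For $u\in\mathscr{S}$ and $t>0$, the set $N_t=\{x\in B_1:r_u(x)>0,\ r_u(x)|Du(x)|\le t\}$ satisfies
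\[
\int_{N_t}|Du|^2\dd x\le Ct^{2-q}\qquad\text{and}\qquad\int_{N_t}\frac{|Du|}{r_u}\dd x\le Ct^{1-q}.
\]
\end{cor}

\begin{proof}
The integrands are $(r_u|Du|)^2r_u^{-2}$ and $(r_u|Du|)r_u^{-2}$. Apply \eqref{allorders} with $l=1$.
\end{proof}

\begin{rem}
The exponents in Theorem \ref{full} cannot be improved. Let $g$ be Euclidean and let $U\colon\R^2\to\mathcal{N}$ be a non-constant harmonic map of finite energy. The maps $u_\lambda(y,z)=U(z/\lambda)$ are smooth and harmonic, and their energy in $B_8$ stays bounded as $\lambda\to0$. However, $\int_{B_1}|D^lu_\lambda|^p\dd x\ge c\lambda^{2-lp}$ for small $\lambda$, which is unbounded if $p>2/l$. Furthermore, \eqref{epsreg} implies $r_{u_\lambda}\le C(|z|+\lambda)$, so \eqref{allorders} fails for $q=0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.

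\bibitem{Alm} F. J. Almgren, Jr., \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{Bet} F. Bethuel, On the singular set of stationary harmonic maps, \emph{Manuscripta Math.} 78 (1993), 417--443.

\bibitem{CN} J. Cheeger and A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, \emph{Comm. Pure Appl. Math.} 66 (2013), 965--990.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} 72 (1993), 247--286.

\bibitem{Eva} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, \emph{Arch. Rational Mech. Anal.} 116 (1991), 101--113.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GB} K. Gro{\ss}e-Brauckmann, Interior and boundary monotonicity formulas for stationary harmonic maps, \emph{Manuscripta Math.} 77 (1992), 89--95.

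\bibitem{Hel} F. H\'elein, R\'egularit\'e des applications faiblement harmoniques entre une surface et une sph\`ere, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 311 (1990), 519--524.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{Jon} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990), 1--15.

\bibitem{LS} T. Lamm and B. Sharp, Global estimates and energy identities for elliptic systems with antisymmetric potentials, \emph{Comm. Partial Differential Equations} 41 (2016), 579--608; arXiv:1404.7709.

\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} 149 (1999), 785--829.

\bibitem{LR} F.-H. Lin and T. Rivi\`ere, Energy quantization for harmonic maps, \emph{Duke Math. J.} 111 (2002), 177--193.

\bibitem{LW} F.-H. Lin and C. Wang, \emph{The Analysis of Harmonic Maps and Their Heat Flows}, World Scientific, 2008.

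\bibitem{MR} R. Moser and J. Roberts, Partial regularity for harmonic maps into spheres at a singular or degenerate free boundary, arXiv preprint, October 2020.

\bibitem{NV1} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} 185 (2017), 131--227.

\bibitem{NV2} A. Naber and D. Valtorta, Energy identity for stationary Yang Mills, \emph{Invent. Math.} 216 (2019), 847--925.

\bibitem{NV3} A. Naber and D. Valtorta, Energy identity for stationary harmonic maps, arXiv:2401.02242.

\bibitem{Pri} P. Price, A monotonicity formula for Yang--Mills fields, \emph{Manuscripta Math.} 43 (1983), 131--166.

\bibitem{Riv} T. Rivi\`ere, Conservation laws for conformally invariant variational problems, \emph{Invent. Math.} 168 (2007), 1--22.

\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981), 1--24.

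\bibitem{Sch} R. Schoen, Analytic aspects of the harmonic map problem, in \emph{Seminar on Nonlinear Partial Differential Equations}, Springer, 1984, 321--358.

\bibitem{Sem} S. Semmes, A primer on Hardy spaces, and some remarks on a theorem of Evans and M\"uller, \emph{Comm. Partial Differential Equations} 19 (1994), 277--319.

\bibitem{Sim} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.

\end{thebibliography}

\end{document}
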